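\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}
\def\N{\mathbb N}
\newcommand{\Sing}{\operatorname{Sing}(\Sigma)}
\newcommand{\Sat}{\operatorname{Sat}}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\Int}{\operatorname{int}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{theorem}{section}

\title{The strong Sard conjecture on Martinet surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a smooth totally nonholonomic distribution of rank two on a three-dimensional manifold, consider the set of end-points of the singular horizontal paths issuing from a given point. Belotto da Silva and Rifford proved that this set has zero area when the Martinet surface is smooth. Under the same assumption we prove that its Hausdorff dimension is at most one, as predicted by the strong Sard conjecture, and that no finer bound by a Hausdorff measure holds. The bound persists when the Martinet function has critical points of finite Milnor number, hence outside a set of distributions of infinite codimension. When the singular set of the Martinet surface is only assumed not to be transverse to the distribution, we prove without analyticity that the area is zero. This is again optimal: one singular point suffices to produce a set of dimension two. The main tool is a Sard theorem for planar vector fields with controlled divergence.
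\end{abstract}

\section{Introduction}

Let $M$ be a connected three-dimensional manifold with an auxiliary Riemannian metric, and let $\Delta$ be a rank-two distribution on $M$. Both are smooth, which always means $C^\infty$. We assume throughout that $\Delta$ is totally nonholonomic: the iterated brackets of its local sections span every tangent space. A path $\gamma\in W^{1,2}([0,1],M)$ is horizontal if it is almost everywhere tangent to $\Delta$. The horizontal paths issuing from $x\in M$ form a Hilbert manifold, and the critical points of the end-point map $\gamma\mapsto\gamma(1)$ on this manifold are called singular. We denote by $\mathcal X^x\subset M$ the set of their end-points, and refer to \cite{Mon} for background.

Write locally $\Delta=\ker\alpha$ and $\alpha\wedge d\alpha=h\,\mathrm{vol}$. We call $h$ a Martinet function. Its zero set does not depend on the choices made and is the Martinet surface $\Sigma$. A non-constant horizontal path is singular if and only if it lies in $\Sigma$ \cite[Appendix A]{BR}. In dimension three the Sard conjecture therefore takes the following two forms, which we name as in \cite{BFPR}:\footnote{In \cite{BPR} the word ``strong'' is attached to the first form. Here it always refers to the second.}
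\begin{itemize}
\item[] \emph{Sard conjecture:} $\mathcal H^2(\mathcal X^x)=0$ for every $x\in M$.
\item[] \emph{Strong Sard conjecture:} $\dim_H\mathcal X^x\le1$ for every $x\in M$.
\end{itemize}

Zelenko and Zhitomirskii \cite{ZZ} established the strong form for generic distributions. Belotto da Silva and Rifford \cite{BR} established the first form when $\Sigma$ is smooth, and also when $\Delta$ is analytic and tangent to the singular set of $\Sigma$. The strong form for all analytic distributions is due to Belotto da Silva, Figalli, Parusi\'nski and Rifford \cite{BFPR}. In higher dimension, the divergence method of \cite{BR} was extended in \cite{BPR}, and smooth counterexamples to the Sard conjecture were found recently by Lerario, Rizzi and Tiberio \cite{LRT} and by Wang and Zelenko \cite{WZ}. Our first result proves the strong form under the assumption of \cite[Theorem 1.1]{BR}.

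\begin{theorem}\label{THMsmooth}
If the Martinet surface $\Sigma$ is a smooth submanifold of $M$, then $\mathcal X^x$ has Hausdorff dimension at most $1$ for every $x\in M$.
\end{theorem}

The proof starts from the observation of \cite{BR} that the trace of $\Delta$ on $\Sigma$ is spanned by a vector field $V$ with controlled divergence. There may be uncountably many separatrices, and $V$ has no first integral in general, so we can neither count the separatrices nor apply Sard's theorem. Instead we surround the zeros of $V$ by an algebraic curve of degree $O(d)$ along which $|V|=O(d^{-N})$, with $N$ arbitrary. Polynomial approximation of this kind is the basis of Yomdin's quantitative Sard theorem \cite{Yom}. Planar topology then shows that the separatrices leaving a transversal gather into $O(d^4)$ strips, and the control of the divergence shows that each strip has width $O(d^{-N})$.

Let us turn to singular Martinet surfaces. We denote by $\Sing$ the closed set of points of $\Sigma$ near which $\Sigma$ is not a smooth submanifold. We call $p\in\Sing$ \emph{tame} if, in some smooth chart around $p$, the set $\Sigma$ is the zero set of a reduced analytic function $f$, and the one-dimensional strata of $\{f=0,\ df=0\}$ are tangent to $\Delta$. This is the assumption of \cite[Theorem 1.2]{BR}, except that $\Delta$ need not be analytic.

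\begin{theorem}\label{THMtame}
If every point of $\Sing$ is tame, then $\mathcal X^x$ has Hausdorff dimension at most $1$ for every $x\in M$.
\end{theorem}

A smooth germ of finite Milnor number is, in suitable smooth coordinates, a polynomial with an isolated complex critical point \cite{Tou}. This gives the following consequence.

\begin{corollary}\label{CORmilnor}
If the Martinet function has finite Milnor number at each of its critical points on $\Sigma$, then the strong Sard conjecture holds for $\Delta$.
\end{corollary}

The germs of infinite Milnor number form a set of infinite codimension \cite{Tou}, and in the normal form $\alpha=dz-A\,dx$ the Martinet function $\partial_yA$ is arbitrary. In this sense, Corollary \ref{CORmilnor} covers all smooth distributions outside a set of infinite codimension.

Our third result assumes no analyticity at all. In a chart, set
$$
\Bx(q,r):=\bigl\{q' \ \big|\ |q'-q|\le r,\ |\alpha_q(q'-q)|\le r^2\bigr\}.
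$$
We call a set \emph{$\Delta$-null} if, locally, it can be covered by countably many boxes $\Bx(q_i,r_i)$ with $\sum r_i^2$ arbitrarily small. By Taylor's formula this depends neither on the chart nor on $\alpha$. A set of diameter $\delta$ lies in a box with $r^2=O(\delta)$, so sets of zero $\mathcal H^1$ measure are $\Delta$-null. So is the set of points at which a compact $C^1$ arc is tangent to $\Delta$: cut the arc into $n$ pieces, and note that each piece containing such a point lies in a box with $r^2=o(1/n)$. Countable unions of $\Delta$-null sets are $\Delta$-null.

\begin{theorem}\label{THMnull}
If $\Sing$ is $\Delta$-null, then $\mathcal H^2(\mathcal X^x)=0$ for every $x\in M$.
\end{theorem}

Theorem \ref{THMnull} contains both main theorems of \cite{BR}. It is natural to hope that its conclusion can be improved to $\dim_H\mathcal X^x\le1$, or that the tangency assumptions can be removed as in \cite{BFPR}. Our last result shows that both hopes are false. A gauge is a continuous nondecreasing function $\Psi:[0,1]\to[0,\infty)$ with $\Psi(0)=0$, and $\mathcal H^\Psi$ is the associated Hausdorff measure.

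\begin{theorem}\label{THMex}
Each of the following is realized by a smooth totally nonholonomic distribution of rank two on $\R^3$.
\begin{itemize}
\item[(i)] Given a gauge such that $\Psi(t)/t^s\to\infty$ as $t\to0$ for every $s>1$: the surface $\Sigma$ is smooth and $\mathcal X^0$ is not $\sigma$-finite for $\mathcal H^\Psi$.
\item[(ii)] Given a gauge such that $\Psi(t)/t^2\to\infty$ as $t\to0$: the set $\Sigma\setminus\{0\}$ is a smooth surface and $\mathcal X^0$ is not $\sigma$-finite for $\mathcal H^\Psi$.
\item[(iii)] A diffeomorphism of $\R^3$ maps $\Sigma$ onto the union of two transverse planes, and $\mathcal H^2(\mathcal X^0)>0$.
\end{itemize}
\end{theorem}

By (i) with $\Psi(t)=t$, the set $\mathcal X^x$ in Theorem \ref{THMsmooth} need not be a countable union of rectifiable curves, in contrast with the generic and analytic cases. By (ii) with $\Psi(t)=t^2\log(e/t)$, a single singular point can make $\mathcal X^x$ two-dimensional, although its area is zero by Theorem \ref{THMnull}. So the strong Sard conjecture fails as soon as one arbitrary singular point is allowed in Theorem \ref{THMsmooth}. By (iii), tangency cannot be dropped from Theorems \ref{THMtame} and \ref{THMnull}. We do not know whether Theorem \ref{THMsmooth} extends to Lipschitz Martinet surfaces.

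Example (i) is modeled on the familiar Cantor sets of critical values of smooth functions \cite{BN}. In (ii) and (iii), a path chooses between two sheets of $\Sigma$ above each of a sequence of accumulating bumps. This device appears in \cite{LRT}, where it is traced back to Kupka \cite{Kup}. What is added here is the control of the singularities of $\Sigma$.

Section \ref{SECsmooth} reduces Theorem \ref{THMsmooth} to a statement on planar vector fields, Proposition \ref{PROPplane}, which is proved in Section \ref{SECplane}. Theorems \ref{THMtame}, \ref{THMnull} and \ref{THMex} are proved in Sections \ref{SECtame}, \ref{SECnull} and \ref{SECex}. Two auxiliary lemmas are left to the appendices.

\section{Proof of Theorem \ref{THMsmooth}}\label{SECsmooth}

We make no assumption on $\Sigma$ until the last lines of this section. Let $\Sigma_{tr}$ (resp.\ $\Sigma_{tan}$) be the set of points $p$ near which $\Sigma$ is a smooth surface and at which $T_p\Sigma\ne\Delta(p)$ (resp.\ $T_p\Sigma=\Delta(p)$). Let $\Sigma_{low}$ be the set of points near which $\Sigma$ is a submanifold of dimension at most one. Thus
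$$
\Sigma=\Sigma_{tr}\cup\Sigma_{tan}\cup\Sigma_{low}\cup\Sing .
$$
By \cite[Lemma 2.1]{BR}, applied locally, $\Sigma_{tan}$ is covered by countably many smooth curves.

The line field $\Delta\cap T\Sigma$ foliates $\Sigma_{tr}$ by curves, which we call orbits. Any point of a non-compact orbit divides it into two half-orbits. If a half-orbit has finite length and converges in $M$, its limit is called its end, and lies in $\Sigma_{tan}\cup\Sing$. For $E\subset\Sigma$, let $\mathcal O(E)$ be the union of the orbits which have a half-orbit of finite length with end in $E$.

For $K\subset\Sigma_{tr}$, let $\Sat(K)$ be the union of the orbits meeting $K$. On the double cover of $\Sigma_{tr}$ which orients the line field, the unit speed flow is a smooth map. Hence $\Sat(K)$ is covered by countably many Lipschitz images of subsets of $K\times\R$, and
\begin{equation}\label{EQsat}
\dim_H\Sat(K)\le\dim_HK+1,\qquad \mathcal H^1(K)=0\ \Longrightarrow\ \mathcal H^2(\Sat(K))=0 .
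\end{equation}

\begin{lemma}\label{LEMdec}
For every $x\in M$, the set $\mathcal X^x$ is contained in the union of $\mathcal O(\Sigma_{tan})$, $\mathcal O(\Sing)$, $\Sing$ and countably many smooth curves.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMdec}]
Countably many curves cover $\{x\}$, $\Sigma_{low}$, $\Sigma_{tan}$ and the orbit of $x$, if there is one. Let $y\in\mathcal X^x\cap\Sigma_{tr}$ be a point whose orbit does not contain $x$, and let $\gamma$ be a horizontal path in $\Sigma$ from $y$ to $x$. As long as $\gamma$ stays in $\Sigma_{tr}$, the local first integrals of the foliation are constant along it, so it stays in the orbit of $y$. Hence there is a first time $t_0$ with $\gamma(t_0)\notin\Sigma_{tr}$. The arc-length coordinate of $\gamma(t)$ on the orbit has bounded variation, so it has a finite limit as $t\uparrow t_0$. This limit is not the coordinate of a point of the orbit. Therefore $\gamma(t_0)$ is the end of a half-orbit of finite length.
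\end{proof}

Complete $\alpha$ into a local coframe with $\mathrm{vol}=\alpha\wedge\beta_1\wedge\beta_2$. Then, for some smooth one-form $\theta$,
$$
d\alpha=\theta\wedge\alpha+h\,\beta_1\wedge\beta_2 .
$$
Let $F$ be any smooth map from a surface into $\Sigma$, with values in the domain of this coframe. Since $h\circ F=0$, the forms $\eta=F^*\alpha$ and $\vartheta=F^*\theta$ satisfy
\begin{equation}\label{EQfrob}
d\eta=\vartheta\wedge\eta .
\end{equation}
On an open subset of $\R^2$, define the vector field $V$ by $\iota_V(du_1\wedge du_2)=\eta$. Then (\ref{EQfrob}) reads $\operatorname{div}V=\vartheta(V)$, which is the control of the divergence found in \cite[Lemma 2.3]{BR}. Note that $-V$ satisfies the same identity.

Let $\varphi_t$ be the flow of $V$. We call a non-constant orbit of $V$ \emph{captured} if, for a point $u$ on it, the curve $(\varphi_t(u))_{t\ge0}$ stays in a compact subset of the domain and
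$$
\lim_{t\to+\infty}V(\varphi_t(u))=0,\qquad \sup_{t\ge0}\Bigl|\int_0^t\vartheta(V)(\varphi_s(u))\,ds\Bigr|<\infty .
$$
The following result is the key to Theorems \ref{THMsmooth} and \ref{THMtame}.

\begin{proposition}\label{PROPplane}
Let $\eta,\vartheta$ be smooth one-forms satisfying (\ref{EQfrob}) on an open set $\Omega\subset\R^2$, and let $V$ be the associated vector field. Then there is a subset of $\Omega$ of Hausdorff dimension zero which meets every captured orbit of $V$.
\end{proposition}

\begin{lemma}\label{LEMtan}
The set $\mathcal O(\Sigma_{tan})$ has Hausdorff dimension at most $1$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMtan}]
Cover $\Sigma_{tan}$ by countably many smooth parametrizations $F:\Omega\to\Sigma$, small enough for $\alpha$ and $\theta$ to be defined on their images. The zeros of $V$ are the points of $F^{-1}(\Sigma_{tan})$. Consider a half-orbit of finite length with end in $\Sigma_{tan}\cap F(\Omega)$. A tail of it is the image of a positive half-orbit of $V$ or $-V$ converging to a zero of $V$. Since the length is finite, the integrals of $\theta$ along its subarcs are bounded, so this orbit of $\pm V$ is captured. By Proposition \ref{PROPplane}, $\mathcal O(\Sigma_{tan})\subset\Sat(K)$ for some $K\subset\Sigma_{tr}$ of dimension zero, and (\ref{EQsat}) applies.
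\end{proof}

If $\Sigma$ is smooth, then $\Sing$ is empty, and Theorem \ref{THMsmooth} follows from Lemmas \ref{LEMdec} and \ref{LEMtan}.

\section{Proof of Proposition \ref{PROPplane}}\label{SECplane}

\subsection{Overview of the proof}

Let $T\subset\Omega$ be a compact segment transverse to $V$, let $Q\subset\Omega$ be a finite union of closed squares with $T\subset\Int Q$, and let $\Lambda\in\N$. Let $K$ be the set of $u\in T$ such that $V(\varphi_t(u))\to0$ as $t\to+\infty$ and
\begin{equation}\label{EQK}
\varphi_t(u)\in\Int Q\setminus T,\qquad\Bigl|\int_0^t\vartheta(V)(\varphi_s(u))\,ds\Bigr|\le\Lambda\qquad\forall t>0 .
\end{equation}
A captured orbit crosses some such segment $T$ with rational end-points. There is a last crossing, because $|V|$ is bounded below on $T$. The last crossing point lies in $K$ for some $\Lambda$ and some $Q$ with rational vertices. Since there are countably many such triples $(T,Q,\Lambda)$, it suffices to prove that $\dim_HK=0$.

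Fix an integer $N\ge1$. In this section, constants may depend on all the above data, but not on the integer $d$. We shall prove that, for large $d$,
\begin{equation}\label{EQcover}
K\text{ is covered by } Cd^4 \text{ intervals of length } Cd^{-N}.
\end{equation}
This gives $\dim_HK\le4/N$, and $N$ is arbitrary.

\subsection{An algebraic neighborhood of the zeros}

\begin{lemma}\label{LEMalg}
For every large $d$ there is an open set $U\subset\R^2$, with at most $Cd^2$ connected components, such that:
\begin{itemize}
\item[(i)] $\overline U\cap T=\emptyset$, and $|V|\ge d^{-N}$ on $Q\setminus U$;
\item[(ii)] $\partial U\cap\Int Q$ is the union of at most $Cd^2$ smooth embedded non-closed arcs of length at most $1$, on which $|V|\le Cd^{-N}$.
\end{itemize}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMalg}]
Using a cutoff, extend $V|_Q$ to a smooth vector field on a square containing $Q$. By Jackson's theorem \cite{Tim}, there are a constant $C_N\ge1$ and, for each $d$, a polynomial vector field $P$ of degree at most $d$ such that $|P-V|\le\epsilon:=C_Nd^{-N}$ on $Q$. Choose $\lambda\in(2\epsilon,3\epsilon)$ such that $\lambda^2$ is a regular value of $|P|^2$ and the curve $\Gamma=\{|P|=\lambda\}$ contains no side of the squares forming $Q$. Set $U=\{|P|<\lambda\}$, so that $\partial U=\Gamma$. Then $|V|\ge\epsilon$ on $Q\setminus U$ and $|V|\le4\epsilon$ on $Q\cap\overline U$. This gives (i) for large $d$.

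The curve $\Gamma$ is smooth and algebraic of degree at most $2d$, so it has $O(d^2)$ components \cite{Mil}. Each is a circle or a properly embedded line, so $U$ also has $O(d^2)$ components. A line not contained in $\Gamma$ meets it in at most $2d$ points. Hence $\Gamma\cap\partial Q$ has $O(d)$ points and, by the Cauchy--Crofton formula, $\Gamma\cap Q$ has length $O(d)$. Cutting the components of $\Gamma\cap\Int Q$ into arcs of length at most $1$ gives (ii).
\end{proof}

\subsection{Counting the strips}

By Lemma \ref{LEMalg}(i), the positive orbit of any $u\in K$ enters $U$. Let $q(u)\in\partial U\cap\Int Q$ be its first point in $\overline U$, and let $\gamma(u)$ be the orbit arc from $u$ to $q(u)$. By (\ref{EQK}), these arcs are simple and pairwise disjoint, and $\gamma(u)\cap T=\{u\}$.

Fix one of the arcs $c$ of Lemma \ref{LEMalg}(ii). Order $T$, and let $u_1<\dots<u_n$ be points of $K$ such that $q_i:=q(u_i)\in c$. Put $\gamma_i=\gamma(u_i)$, and let $c_i$ be the compact subarc of $c$ between $q_i$ and $q_{i+1}$. Then
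$$
J_i:=[u_i,u_{i+1}]\cup\gamma_i\cup\gamma_{i+1}\cup c_i
$$
is a Jordan curve contained in $\Int Q\setminus U$. In a thin flow box around $T$, it consists of three sides of a rectangle. Let $D_i$ be the component of $\mathbb S^2\setminus J_i$ containing the inside of this rectangle, where $\mathbb S^2=\R^2\cup\{\infty\}$. The orbits issuing from $(u_i,u_{i+1})$ enter $D_i$, and those arriving at $[u_i,u_{i+1}]$ come from outside $\overline{D_i}$. Moreover
\begin{equation}\label{EQT}
\overline{D_i}\cap T=[u_i,u_{i+1}].
\end{equation}

\begin{lemma}\label{LEMdisj}
The sets $D_1,\dots,D_{n-1}$ are pairwise disjoint.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMdisj}]
No arc $\gamma_k$ meets $D_i$. This is clear for $k=i,i+1$. For the other indices, $\gamma_k$ starts outside $\overline{D_i}$ by (\ref{EQT}) and can meet $J_i$ only at its last point. In particular no $q_k$ lies in $D_i$.

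Let $j\ne i$. Each component of $c_j\setminus c_i$ is disjoint from $J_i$ and contains $q_j$ or $q_{j+1}$, so it does not meet $D_i$. Thus $J_j\cap D_i=\emptyset$, and $D_i$ lies in one component of $\mathbb S^2\setminus J_j$. By (\ref{EQT}), this component is not $D_j$.
\end{proof}

\begin{lemma}\label{LEMthin}
There is a constant $C_0$ such that, if $D_i\subset Q\setminus U$, then $|u_{i+1}-u_i|\le C_0d^{-N}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMthin}]
The closed disc $\overline{D_i}$ lies in $Q\setminus U$, so it contains no zero of $V$. Let $u\in(u_i,u_{i+1})$. If the positive orbit of $u$ stayed in $\overline{D_i}$, the Poincar\'e--Bendixson theorem would give a periodic orbit in $\overline{D_i}$, and this orbit would enclose a zero. So the orbit of $u$ returns to $J_i$. Let $\gamma$ be its arc up to the first return point $q$.

Since $\gamma$ reaches $q$ from inside $D_i$, the point $q$ is not on $[u_i,u_{i+1}]$. By uniqueness of orbits, it is not on $\gamma_i\cup\gamma_{i+1}$ either. Hence $q\in c_i$, and $\gamma\cap T=\{u\}$.

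We have no bound on the length of $\gamma$, but we can bound the integral of $\vartheta$ along it. The arcs $\gamma$, $[u_i,u]$, $\gamma_i$ and the part of $c$ between $q_i$ and $q$ bound a Jordan domain contained in $Q$. By Stokes' formula and (\ref{EQK}),
$$
\Bigl|\int_\gamma\vartheta\Bigr|\le\Lambda':=\Lambda+\bigl(\operatorname{length}(T)+1\bigr)\sup_Q|\vartheta|+\int_Q|d\vartheta| .
$$
Lemma \ref{LEMflux}, applied on $\{V\neq0\}$, and Lemma \ref{LEMalg}(ii) now give
$$
\int_{[u_i,u_{i+1}]}|\eta|\le2e^{\Lambda'}\int_c|\eta|\le Cd^{-N}.
$$
Since $T$ is transverse to $V$, the density $|\eta|$ is bounded below on $T$, and the lemma follows.
\end{proof}

We can now prove (\ref{EQcover}). Suppose that the points $u_i$ are at mutual distances greater than $C_0d^{-N}$. By Lemma \ref{LEMthin}, each $D_i$ meets $U$ or $\mathbb S^2\setminus\Int Q$. Both sets are disjoint from $J_i$, so $D_i$ contains a whole component of one of them. By Lemmas \ref{LEMalg} and \ref{LEMdisj}, $n\le Cd^2$.

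There are at most $Cd^2$ arcs $c$. Hence any subset of $K$ with mutual distances greater than $C_0d^{-N}$ has at most $Cd^4$ points. A maximal such subset yields (\ref{EQcover}), and Proposition \ref{PROPplane} is proved.

\section{Proof of Theorem \ref{THMtame}}\label{SECtame}

Cover $\Sing$ by countably many small charts $\mathcal V$ as in the definition of a tame point. Fix one of them and set $B=\{f=0,\ df=0\}$. This set contains $\Sing\cap\mathcal V$ and is a locally finite union of points and horizontal curves. In particular $\dim_H\Sing\le1$, and only countably many orbits meet $B$. By Lemmas \ref{LEMdec} and \ref{LEMtan}, it suffices to prove that the orbits in $\mathcal O(B)$ which avoid $B$ form a set of dimension at most $1$.

We use resolution of singularities \cite{Hir,BM} in the following form. If $\mathcal V$ is small enough, there are an analytic surface $S_0$ and a proper analytic map $\sigma_0:S_0\to\Sigma\cap\mathcal V$ such that $\sigma_0^{-1}(B)$ is a normal crossings curve, whose complement is mapped diffeomorphically onto $(\Sigma\cap\mathcal V)\setminus B$. As in \cite{BR}, it is convenient to turn this curve into a boundary.

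\begin{lemma}\label{LEMres}
There are a smooth surface with boundary $S$ and a smooth proper map $\sigma:S\to\Sigma\cap\mathcal V$ which sends $\partial S$ into $B$ and the interior of $S$ diffeomorphically onto $(\Sigma\cap\mathcal V)\setminus B$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMres}]
Cutting $S_0$ along $\sigma_0^{-1}(B)$ gives a surface with corners $S_1$ and a map $\sigma_1$ with the required properties. Identify a neighborhood of each corner with a neighborhood of $0$ in the quadrant $\{\operatorname{Re}w\ge0,\ \operatorname{Im}w\ge0\}$. Taking $\zeta=w^2$ as a new coordinate there turns $S_1$ into a surface with smooth boundary $S$.

Let $\chi$ be a smooth nondecreasing function on $[0,\infty)$ which is flat at $0$, positive elsewhere, and equal to $1$ outside a small neighborhood of $0$. Define a homeomorphism $\kappa:S\to S_1$ by $\zeta\mapsto\chi(|\zeta|^{1/2})\,\zeta^{1/2}$ near each corner and by the identity elsewhere. It is smooth, and it is a diffeomorphism away from the corners. Take $\sigma=\sigma_1\circ\kappa$.
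\end{proof}

Fix a collar $\partial S\times[0,1)\subset S$. For each of the countably many components $\Gamma$ of $\partial S$, define a smooth map
$$
F:\Gamma\times\R\longrightarrow\Sigma,\qquad F(\tau,s)=\sigma\bigl(\tau,e^{-1/s^2}\bigr).
$$
Its domain is diffeomorphic to $\R^2$ or to $\R^2\setminus\{0\}$, so Proposition \ref{PROPplane} applies to $\eta=F^*\alpha$ and $\vartheta=F^*\theta$.

We claim that $\eta$, and so $V$, vanishes at every point of $\{s=0\}$. Indeed $\partial_sF=0$ there. Moreover $\tau\mapsto F(\tau,0)$ is a smooth curve in $B$. Where its velocity is not zero, it lies in the one-dimensional strata of $B$ except at isolated parameters. By continuity it is horizontal everywhere, which proves the claim.

Now take a half-orbit of finite length which avoids $B$ and has its end $e$ in $B$. Since $\sigma$ is proper, the lift of a tail to $S$ approaches the compact set $\sigma^{-1}(e)\subset\partial S$. A smaller tail therefore lies in the collar of one component $\Gamma$. It is the image under $F$ of a curve in $\{s>0\}$ which is relatively compact in $\Gamma\times\R$ and along which $s\to0$.

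On $\{s>0\}$ the map $F$ is a diffeomorphism onto an open subset of $\Sigma$. Hence this curve is a positive half-orbit of $V$ or $-V$, along which $V\to0$ by the claim. The integrals of $\vartheta$ along its subarcs are integrals of $\theta$ along subarcs of the original half-orbit, so they are bounded. The orbit of $\pm V$ is thus captured. It stays in $\{s>0\}$, so $F$ maps it into the original orbit.

By Proposition \ref{PROPplane}, all the orbits under consideration meet a countable union of smooth images of sets of dimension zero. Theorem \ref{THMtame} follows from (\ref{EQsat}).

\section{Proof of Theorem \ref{THMnull}}\label{SECnull}

A box $\Bx(q,r)$ has diameter at most $2r$, so $\mathcal H^2(\Sing)=0$. By Lemmas \ref{LEMdec} and \ref{LEMtan}, it remains to prove that $\mathcal H^2(\mathcal O(\Sing))=0$.

Let $\mathcal V$ be a coordinate ball as in Lemma \ref{LEMlines}, small enough for $\alpha$, $\theta$ and the frame $e_1,e_2,e_3$ to be defined near its closure. Let $\mathcal V'\Subset\mathcal V$ be a smaller ball. Countably many such balls $\mathcal V'$ cover $\Sigma$, so it suffices to treat $\mathcal O(E)$ for $E=\Sing\cap\mathcal V'$.

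\begin{lemma}\label{LEMbox}
There is $C>0$ such that every box $\Bx(q,r)$ meeting $\mathcal V'$, with $r$ small, is contained in an open parallelepiped $\Pi\Subset\mathcal V$ of diameter at most $Cr$ with the following property. For each closed face $\Phi$ of $\Pi$, the set $\Phi\cap\Sigma_{tr}$ lies in a one-dimensional smooth submanifold of $\Sigma_{tr}$, and
$$
\int_{\Phi\cap\Sigma_{tr}}|\alpha|\le Cr^2 .
$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMbox}]
Use the affine coordinates $u_1,u_2,u_3$ with origin $q$ and basis $e_1(q),e_2(q),e_3(q)$, so that $du_3=\alpha_q$. On the box we have $|u_1|,|u_2|\le C_1r$ and $|u_3|\le r^2$, with $C_1$ uniform. By Sard's theorem, choose $a_1,a_2\in(C_1r,2C_1r)$ and $a_3\in(r^2,2r^2)$ such that $\pm a_i$ are regular values of $u_i$ on $\Sigma_{tr}\cap\mathcal V$. Set $\Pi=\{|u_i|<a_i,\ i=1,2,3\}$.

Let $\Phi$ be a face on which $u_i$ is constant, and let $j\ne i$. The level sets of $u_j$ in $\Phi$ are segments parallel to one of the basis vectors, so each meets $\Sigma$ in at most $m$ points. By the area formula, $\int_{\Phi\cap\Sigma_{tr}}|du_j|\le2ma_j$. Since $\alpha=du_3+O(r)$ on $\overline\Pi$, we obtain
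$$
\int_{\Phi\cap\Sigma_{tr}}|\alpha|\le2ma_3+O\bigl(r(a_1+a_2+a_3)\bigr)=O(r^2).\qedhere
$$
\end{proof}

Let $T\subset\Sigma_{tr}\cap\mathcal V$ be a compact smooth arc transverse to the orbits. Let $K_T$ be the set of $u\in T$ from which there issues a half-orbit that lies in $\mathcal V$, has length at most $1$, meets $T$ only at $u$, and has its end in $E$. Choose countably many such arcs $T$ so that every non-trivial orbit arc in $\mathcal V$ crosses one of them. By considering last crossings, we see that $\mathcal O(E)$ is contained in the union of the sets $\Sat(K_T)$. By (\ref{EQsat}), it suffices to prove that $\mathcal H^1(K_T)=0$.

Cover $E$ by boxes $\Bx(q_k,r_k)$ meeting $E$, with $\sum r_k^2<\epsilon$, and let $\Pi_k$ be given by Lemma \ref{LEMbox}. The arc $T$ is at positive distance from $E$, so it is disjoint from every $\overline{\Pi_k}$ if $\epsilon$ is small. The half-orbit issuing from a point of $K_T$ ends inside some $\Pi_k$, hence crosses one of its faces. The integral of $\theta$ up to the crossing is bounded by a constant independent of $\epsilon$. Applying Lemma \ref{LEMflux} on $\Sigma_{tr}\cap\mathcal V$ to each face, we get
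$$
\mathcal H^1(K_T)\le C\sum_kr_k^2\le C\epsilon ,
$$
with $C$ independent of $\epsilon$. This proves Theorem \ref{THMnull}.

\section{Proof of Theorem \ref{THMex}}\label{SECex}

In all three examples, $\Delta=\ker(dz-A\,dx)$ for a smooth function $A(x,y,z)$, so that $\Sigma=\{A_y=0\}$. The iterated brackets of $\partial_y$ with $\partial_x+A\partial_z$ are the fields $(\partial_y^kA)\,\partial_z$. So $\Delta$ is totally nonholonomic if $\partial_y^kA$ vanishes nowhere for some $k\ge1$. A rectifiable curve $x\mapsto(x,y(x),z(x))$ in $\Sigma$ along which $z'=A$ becomes a singular horizontal path when it is parametrized with constant speed.

For (i) and (ii), we construct a nonzero measure $\nu$ carried by $\mathcal X^0$ such that
\begin{equation}\label{EQmass}
\nu(W)=o\bigl(\Psi(\operatorname{diam}W)\bigr)\quad\text{uniformly as }\operatorname{diam}W\to0 .
\end{equation}
Every set of finite $\mathcal H^\Psi$ measure is then $\nu$-null, so $\mathcal X^0$ is not $\sigma$-finite.

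Fix a smooth function $\chi\ge0$ on $\R$ which is positive exactly on $(0,1)$. A \emph{bump} on an interval is a positive multiple of $\chi$, transported affinely to that interval. We put $I_n=[\frac1{2n+1},\frac1{2n}]$ for $n\ge1$. Since $|I_n|^{-1}$ grows polynomially, a sum of bumps on the $I_n$ with exponentially decaying heights is smooth.

\subsection{The case of a smooth Martinet surface}

With the convention $\sup\emptyset=0$, set
$$
\delta_{n+1}:=\max\Bigl(e^{-n^2},\ \sup\bigl\{t\in(0,1]\ \big|\ \Psi(t)<(2/3)^nt\bigr\}\Bigr)\qquad(n\ge0).
$$
This sequence is positive and nonincreasing. It decays faster than every geometric sequence, because $\Psi(t)\ge c_st^s$ for every $s>1$, with $c_s>0$.

Let $\mathcal C\subset[0,1]$ be the triadic Cantor set. Let $g$ vanish outside the gaps of $\mathcal C$, and on each gap $J$ of length $3^{-n}$ let $g$ be the bump with $\int_Jg^3=\delta_n$. On $J$ we have $g^{(k)}=O(3^{nk}(3^n\delta_n)^{1/3})$, so $g$ is smooth. Replacing the first few $\delta_n$ by a later term, we may assume that $g\le1/10$. Set
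$$
A=y\bigl(z+g(x)^2\bigr)-\tfrac13y^3+\tfrac23g(x)^3 .
$$
Then $\partial_y^3A=-2$, the surface $\Sigma=\{z=y^2-g^2\}$ is smooth, and $A=\frac23(y^3+g^3)$ on $\Sigma$. Hence the curve $x\mapsto(x,-g(x),0)$ is singular. It joins the origin to $(\xi,0,0)$ for every $\xi\in\mathcal C$.

For $\xi\in\mathcal C$, let $z_\xi$ be the solution of
$$
z'=\tfrac23\bigl((z+g^2)^{3/2}+g^3\bigr),\qquad z(\xi)=0 .
$$
It is nondecreasing. As long as $z\le1/10$ we have $z'\le1/20$, so it is defined on $[\xi,2]$. The function $y_\xi=(z_\xi+g^2)^{1/2}$ is the norm of the continuous map of bounded variation $(\sqrt{z_\xi},g)$. So the curve $x\mapsto(x,y_\xi(x),z_\xi(x))$ is rectifiable and singular, and it lies in $\mathcal X^0$.

The right-hand side of the equation is nondecreasing in $z$ and at least $\frac43g^3$. Therefore, for $\xi<\xi'$ in $\mathcal C$ and $x\in[1,2]$,
\begin{equation}\label{EQsep}
z_\xi(x)-z_{\xi'}(x)\ge z_\xi(\xi')\ge\tfrac43\int_\xi^{\xi'}g^3 .
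\end{equation}
Let $\nu$ be the image, under $(x,\xi)\mapsto(x,y_\xi(x),z_\xi(x))$, of the product of Lebesgue measure on $[1,2]$ and the Cantor measure. Let $W$ have diameter $t\in(\delta_{n+1},\delta_n]$, with $n$ large. By (\ref{EQsep}), for each $x$, all the parameters $\xi$ giving a point of $W$ lie in one of the $2^n$ triadic intervals of length $3^{-n}$ which cover $\mathcal C$. Thus $\nu(W)\le2^{-n}t\le(3/4)^n\Psi(t)$. This proves (\ref{EQmass}) and assertion (i).

\subsection{The case of one singular point}

We first construct a family of singular curves, and then make $\Sigma$ smooth off the origin without moving them. Let $g_n$ be the bump on $I_n$ with $\frac8{15}\int g_n^5=2^{-n}$. Set $g=\sum g_n$ and
$$
A_0=\int_0^y\bigl(s^2-g(x)^2\bigr)^2\,ds .
$$
We have $\partial_y^5A_0=24$. On $\{y=\pm g\}$ we have $A_0=\frac8{15}y^5$ and $\partial_yA_0=\partial_y^2A_0=0$. For $\omega\in\{-1,1\}^{\{1,2,\dots\}}$, put
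$$
y_\omega=\sum_n\omega_ng_n,\qquad z_\omega(x)=\tfrac8{15}\int_0^xy_\omega^5,\qquad\gamma_\omega(x)=\bigl(x,y_\omega(x),z_\omega(x)\bigr),
$$
where $x\in[0,1]$. These smooth curves start at the origin and are singular for $A_0$.

Take integers $m_n>n$ with $m_{n+1}\ge m_n+2$, and set $N(k)=\#\{n\mid m_n\le k\}$. We choose them increasing so fast that
\begin{equation}\label{EQsparse}
4^{N(k)}=o\Bigl(\inf_{0<t\le2^{-k}}\Psi(t)/t^2\Bigr)\qquad\text{as }k\to\infty .
\end{equation}
Let $\mathcal W$ be the compact set of sequences such that
$$
\omega_{m_n}=\omega_n\quad\text{and}\quad\omega_{m_n+1}=-\omega_n\qquad\forall n\ge1 .
$$
Let $Z$ be the union of the curves $\gamma_\omega$ with $\omega\in\mathcal W$. It is compact.

\begin{lemma}\label{LEMsheet}
Every point of $Z\setminus\{0\}$ has a neighborhood in which $Z$ is contained in one of the two surfaces $\{y=g(x)\}$ and $\{y=-g(x)\}$.
\end{lemma}

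\begin{proof}[Proof of Lemma \ref{LEMsheet}]
Such a point has $x>0$. If $x$ lies in no $I_n$, then $y=g=0$ on $Z$ near it. Suppose that $x\in I_n$, and let $Z_\pm$ be the union of the curves with $\omega\in\mathcal W$ and $\omega_n=\pm1$. These sets are compact, and $Z_\pm\subset\{y=\pm g\}$ over a neighborhood of $I_n$. It suffices to show that they are disjoint over $I_n$.

Over the interior of $I_n$ this holds because $g>0$. At an end-point, $z_\omega(x)=\sum_{j\ge k}\omega_j2^{-j}$ with $k=n$ or $k=n+1$. No sequence in $\mathcal W$ is eventually constant, so this sum determines all the $\omega_j$ with $j\ge k$. In particular it determines $\omega_{m_n}=\omega_n$.
\end{proof}

Cover $Z\setminus\{0\}$ by countably many open balls $O_j$ such that $Z\cap O_j\subset\{y=\epsilon_jg\}$, with $\epsilon_j=\pm1$. Let $\chi_j\ge0$ be smooth and positive exactly on $O_j$. Choose $\kappa_j>0$ so small that
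$$
\beta=\sum_j\kappa_j\,\chi_j\,\bigl(y-\epsilon_jg(x)\bigr)^2
$$
converges in $C^\infty$ and $|\partial_y^5\beta|\le1$. Then $\beta=\partial_y\beta=0$ on $Z$, and $\partial_y^2\beta>0$ on $Z\setminus\{0\}$. In the same way, construct a smooth function $\rho$ which is positive off $Z$ and flat on $Z$, such that $\partial_y^5\rho$ and $\partial_y^5(y\rho)$ are bounded. Set
$$
A=A_0+\beta+(a+by)\rho,\qquad(a,b)\in\R^2 .
$$
Off $Z$, the derivative of $A_y$ with respect to $(a,b)$ is $(\rho_y,\rho+y\rho_y)\ne0$. By the parametric transversality theorem, for almost every $(a,b)$, zero is a regular value of $A_y$ on $\R^3\setminus Z$. Fix such a pair, small enough that $\partial_y^5A>0$ everywhere.

On $Z$ we have $A=A_0$ and $A_y=0$, so the curves $\gamma_\omega$ with $\omega\in\mathcal W$ are still singular. On $Z\setminus\{0\}$ we have $\partial_y^2A>0$. Hence $dA_y\neq0$ at every point of $\Sigma\setminus\{0\}$, and this set is a smooth surface.

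The set $\mathcal X^0$ contains the points $(x,0,\sum_j\omega_j2^{-j})$ with $x\in[\frac12,1]$ and $\omega\in\mathcal W$. The digits whose indices are not of the form $m_n$ or $m_n+1$ are free, and they determine all the others. Choose them independently and uniformly, choose $x$ uniformly, and let $\nu$ be the law of the resulting point. Each choice of the first $k$ digits has probability at most $2^{-k}4^{N(k)}$, and an interval of length $2^{-k}$ on the $z$-axis is compatible with at most two such choices. So a set $W$ of diameter $t\in(2^{-k-1},2^{-k}]$ satisfies $\nu(W)\le8\cdot4^{N(k)}t^2$. By (\ref{EQsparse}), this proves (\ref{EQmass}) and assertion (ii).

\subsection{The case of a normal crossing}

Put $\epsilon_n=(3/4)^n$, and let $\phi_n$ be the bump on $I_n$ with $\frac16\int\phi_n^3=\epsilon_n$. Its height is much larger than $\epsilon_n$ when $n$ is large, so there is $n_0$ such that
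\begin{equation}\label{EQdrop}
\tfrac16\int(\phi_n-2\epsilon_n)_+^3\ge\tfrac12\epsilon_n\qquad\forall n\ge n_0 .
\end{equation}
Set $\phi=\sum_{n\ge n_0}\phi_n$ and
$$
A=\tfrac12\bigl(\phi(x)-z\bigr)y^2-\tfrac13y^3 .
$$
Then $\partial_y^3A=-2$ and $A_y=y(\phi-z-y)$. The diffeomorphism $(x,y,z)\mapsto(x,y,\phi-z-y)$ maps $\Sigma$ onto two coordinate planes. There are singular curves of two kinds:
$$
\text{(a)}\quad y=0,\ \ z'=0;\qquad\qquad\text{(b)}\quad y=(\phi-z)_+,\ \ z'=\tfrac16(\phi-z)_+^3 .
$$
Start from $(1,0,\zeta)$ with $0<\zeta\le2\epsilon_{n_0}$, and let $x$ decrease. Outside the intervals $I_n$ with $n\ge n_0$, follow (a). Suppose that we reach the right end of $I_n$ with $y=0$, at a height $\zeta_n\in(0,2\epsilon_n]$.

If $\zeta_n\le\epsilon_n$, follow (a) across $I_n$. Otherwise follow (b). As long as $z\ge0$, the height drops by at most $\epsilon_n<\zeta_n$. So it stays positive, and $y=0$ at the left end of $I_n$. By (\ref{EQdrop}), the drop is at least $\epsilon_n/2$. In both cases $0<\zeta_{n+1}\le\frac32\epsilon_n=2\epsilon_{n+1}$, and the construction continues.

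The resulting curve is Lipschitz in $x$ and tends to the origin. Therefore $\mathcal X^0$ contains the rectangle $[\frac12,1]\times\{0\}\times(0,2\epsilon_{n_0}]$. This proves assertion (iii).

\appendix

\section{A flux estimate}

The following lemma is the form in which we use the control of the divergence. Comparisons of this kind between transverse lengths also appear in \cite{BFPR}.

\begin{lemma}\label{LEMflux}
Let $\eta$ be a nowhere vanishing smooth one-form on a surface, with $d\eta=\vartheta\wedge\eta$. Let $T$ be a compact smooth arc transverse to $\ker\eta$. Let $c$ be a Borel subset of a smooth one-dimensional submanifold, with $c\cap T=\emptyset$. Let $K$ be the set of $u\in T$ which are joined to a point of $c$ by an arc $\gamma$ of a leaf of $\ker\eta$ such that $\gamma\cap T=\{u\}$ and $|\int_\gamma\vartheta|\le\Lambda$. Then $K$ is measurable and
$$
\int_K|\eta|\le2e^{\Lambda}\int_c|\eta| .
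$$
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMflux}]
Consider the pairs formed by a point $v\notin T$ of the submanifold and one of the two directions of the leaf at $v$. They form a double cover of an open part of the submanifold. Let $G$ be the set of pairs for which the leaf, followed in that direction, meets $T$ and does so for the first time at an interior point $H(v)$ of $T$. By transversality, $G$ is open and $H$ is smooth on $G$.

If a vector field $X$ is tangent to the leaves, then $L_X\eta=\iota_Xd\eta=\vartheta(X)\,\eta$. Integrating along the leaf arc $\gamma_v$ from $v$ to $H(v)$ gives
$$
|H^*\eta|=\exp\Bigl(\int_{\gamma_v}\vartheta\Bigr)\,|\eta|\qquad\text{on }G .
$$
Up to the end-points of $T$, the set $K$ is the image under $H$ of the Borel set of pairs in $G$ with $v\in c$ and $|\int_{\gamma_v}\vartheta|\le\Lambda$. The lemma follows from the area formula.
\end{proof}

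\section{Lines meeting the Martinet surface}

Bounding the size of a zero set of finite order by counting its points on lines is a standard method, see \cite{Bar}. We need the lines to include horizontal directions.

\begin{lemma}\label{LEMlines}
For every $p\in\Sigma$ there are a coordinate ball $\mathcal V$ centered at $p$, an integer $m$, and a smooth frame $e_1,e_2,e_3$ with $\Delta=\operatorname{Span}\{e_1,e_2\}$ and $\alpha(e_3)=1$, such that every straight line parallel to one of the vectors $e_i(q)$, $q\in\mathcal V$, meets $\Sigma\cap\mathcal V$ in at most $m$ points.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{LEMlines}]
Choose a local frame $X_1,X_2$ of $\Delta$ and a transverse field $X_3$ such that
\begin{equation}\label{EQbr}
[X_1,X_2]=hX_3+b_1X_1+b_2X_2
\end{equation}
for some smooth functions $b_1,b_2$. For a word $I$ in $\{1,2\}$, let $X_Ih$ be the corresponding iterated derivative of $h$. By induction, the $X_3$-component of every iterated bracket of $X_1,X_2$ lies in the ideal generated by the functions $X_Ih$. Since $\Delta$ is totally nonholonomic, $X_Ih(p)\ne0$ for some word $I$. Let $m\ge1$ be the least length of such a word.

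By (\ref{EQbr}) and the Leibniz rule, exchanging two adjacent letters in a word of length $m$ changes $X_Ih$ by an element of the ideal generated by the $X_Jh$ with $|J|<m$. These functions vanish at $p$. So the numbers $X_Ih(p)$ with $|I|=m$ form a nonzero symmetric tensor, and $X^mh(p)\ne0$ for some constant linear combination $X$ of $X_1$ and $X_2$.

Take coordinates in which $X$ is constant. The homogeneous polynomial $v\mapsto D^mh(p)(v,\dots,v)$ is not identically zero on $\Delta(p)$. Hence it is nonzero at both vectors of some basis $e_1,e_2$ of $\Delta(p)$, and at some vector $e_3$ with $\alpha(e_3)=1$. Extend these vectors to a frame as in the statement. On a small ball $\mathcal V$,
$$
D^mh(q')\bigl(e_i(q),\dots,e_i(q)\bigr)\ne0\qquad\forall q,q'\in\mathcal V ,
$$
and the conclusion follows from Rolle's theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bar} C.~B\"ar, Zero sets of solutions to semilinear elliptic systems of first order, \emph{Invent. Math.} 138 (1999), 183--202.

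\bibitem{BN} S.~M.~Bates and A.~Norton, On sets of critical values in the real line, \emph{Duke Math. J.} 83 (1996), 399--413.

\bibitem{BFPR} A.~Belotto da Silva, A.~Figalli, A.~Parusi\'nski and L.~Rifford, Strong Sard conjecture and regularity of singular minimizing geodesics for analytic sub-Riemannian structures in dimension 3, \emph{Invent. Math.} 229 (2022), 395--448.

\bibitem{BPR} A.~Belotto da Silva, A.~Parusi\'nski and L.~Rifford, Abnormal singular foliations and the Sard conjecture for generic co-rank one distributions, \emph{Rev. Mat. Iberoam.} 41 (2025), 1599--1628.

\bibitem{BR} A.~Belotto da Silva and L.~Rifford, The Sard conjecture on Martinet surfaces, \emph{Duke Math. J.} 167 (2018), 1433--1471; arXiv:1608.04122.

\bibitem{BM} E.~Bierstone and P.~D.~Milman, Canonical desingularization in characteristic zero by blowing up the maximum strata of a local invariant, \emph{Invent. Math.} 128 (1997), 207--302.

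\bibitem{Hir} H.~Hironaka, Resolution of singularities of an algebraic variety over a field of characteristic zero I, II, \emph{Ann. of Math.} 79 (1964), 109--326.

\bibitem{Kup} I.~Kupka, Counterexample to the Morse--Sard theorem in the case of infinite-dimensional manifolds, \emph{Proc. Amer. Math. Soc.} 16 (1965), 954--957.

\bibitem{LRT} A.~Lerario, L.~Rizzi and D.~Tiberio, A sub-Riemannian endpoint map with no regular values, arXiv:2609.05991.

\bibitem{Mil} J.~Milnor, On the Betti numbers of real varieties, \emph{Proc. Amer. Math. Soc.} 15 (1964), 275--280.

\bibitem{Mon} R.~Montgomery, \emph{A tour of subriemannian geometries, their geodesics and applications}, Amer. Math. Soc., 2002.

\bibitem{Tim} A.~F.~Timan, \emph{Theory of approximation of functions of a real variable}, Pergamon Press, 1963.

\bibitem{Tou} J.-C.~Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

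\bibitem{WZ} B.~Wang and I.~Zelenko, An equiregular counterexample to the Sard conjecture for sub-Riemannian endpoint maps, arXiv:2610.24080.

\bibitem{Yom} Y.~Yomdin, The geometry of critical and near-critical values of differentiable mappings, \emph{Math. Ann.} 264 (1983), 495--515.

\bibitem{ZZ} I.~Zelenko and M.~Zhitomirskii, Rigid paths of generic 2-distributions on 3-manifolds, \emph{Duke Math. J.} 79 (1995), 281--307.

\end{thebibliography}

\end{document}
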